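\documentclass[10pt,a4paper]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\df}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The Cauchy problem on large time for gaseous stars without symmetry, and the sharp stability time of the Lane--Emden equilibria}
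\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper determines for how long a Lane--Emden star with adiabatic exponent $4/3<\gamma<2$ is stable as a classical solution of the free boundary Euler--Poisson equations, when no symmetry is imposed and vorticity is allowed. In \cite{Rein}, these stars are shown to be stable in the energy norm, provided that the perturbed solution exists. Classical solutions close to them had been controlled on times of order $\log(1/\eps)$, for radial perturbations of size $\eps$ \cite{Jang2}. We prove that every perturbation of size $\eps$ in a weighted Sobolev norm generates a unique solution which remains of size $\eps$ on a time interval of length $c/\eps$. We also show that this stability time is optimal, and that these stars are nonlinearly unstable in this norm: there are arbitrarily small smooth perturbations for which no global classical solution has bounded radius and bounded vorticity.
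\end{abstract}

\section{Introduction}
We first write the equations of a gaseous star and describe their equilibria. We then review what is known about the stability of these equilibria, state our result in an informal way, and explain the method of proof.

\subsection{Formulations of the gaseous star problem}
\subsubsection{Free boundary Euler--Poisson equations}
An inviscid self-gravitating gas occupies a bounded domain $\Omega_t\subset\R^3$ surrounded by vacuum. Its density $\rho$, velocity $v$ and pressure $p$ satisfy
\begin{equation}\label{EP0}
\begin{cases}
\partial_t\rho+\dv(\rho v)=0&\text{in }\Omega_t,\\
\rho D_tv+\nabla p=\rho\,\nabla K*\rho&\text{in }\Omega_t,
\end{cases}
\qquad D_t=\partial_t+v\cdot\nabla,\qquad K(x)=\frac1{4\pi|x|}.
\end{equation}
The boundary moves with the gas, and $\rho$ vanishes on it. The gas is polytropic. In suitable units,
$$p=\frac{\rho^\gamma}{\alpha+1},\qquad \kappa=\gamma-1,\qquad\alpha=\frac1\kappa .$$
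Throughout the paper $4/3<\gamma<2$, that is $1<\alpha<3$.

\subsubsection{Enthalpy formulation}
In terms of the enthalpy $r=\rho^\kappa$, the system becomes
\begin{equation}\label{EP}
\begin{cases}
D_tr+\kappa r\dv v=0,\\
D_tv+\nabla r=F,
\end{cases}
\qquad F=\nabla K*\rho,\qquad \rho=r^\alpha .
\end{equation}
We work in the \emph{physical vacuum} regime, where $r$ is comparable to the distance to the boundary.

\subsubsection{Lane--Emden stars}
A Lane--Emden star is a steady solution $r=b_+=\max(b,0)$, $v=0$, where $b$ is radial and
$$b=K*\bar\rho-c_*\quad\text{on }\R^3,\qquad\bar\rho=b_+^\alpha,\qquad c_*>0.$$
Thus $-\Delta b=b_+^\alpha$, the radial derivative $b'$ is negative away from the origin, and $\Omega_*=\{b>0\}$ is a ball. The scaling $b\mapsto\lambda^{2/(\alpha-1)}b(\lambda\,\cdot)$ gives exactly one such star for each mass (see \cite{Chandra}). We fix one of them, and say that $(r,v)$ is \emph{normalized} if
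\begin{equation}\label{normal}
\int\rho=\int\bar\rho,\qquad\int x\rho=0,\qquad\int\rho v=0.
\end{equation}
These conditions are preserved by the motion. They mean that the gas is observed in the frame of its center of mass, and compared with the star of the same mass.

\subsection{Main result}
Rein \cite{Rein} proved the following conditional result.

\begin{theorem}\label{rein}
For $\gamma>4/3$, a solution of \eqref{EP0} which conserves mass and energy, and starts close to a Lane--Emden star in the sense of the energy, stays close to the translates of this star for as long as it exists.
\end{theorem}

The threshold $4/3$ is sharp; see \cite{Jang1,LinWu} for instability results. Linear stability is studied in \cite{JangMakino,LinZeng}. Lin, Wang and Zhu \cite{LWZ} extended Theorem \ref{rein} to general pressure laws and made it unconditional for radial weak solutions.

The energy controls neither the regularity of the flow nor the position of the surface, so these results do not say how long a perturbed star survives as a classical solution. For such solutions, local existence and uniqueness are treated in \cite{GuLei,LXZ}. Makino \cite{Makino} constructed radial solutions close to a linear oscillation of amplitude $\eps$ on any fixed time interval, and Jang \cite{Jang2} reached times of order $\log(1/\eps)$, also in the radial case. Global results without symmetry are available for expanding stars \cite{HJL}, where the expansion produces decay. A static star has no such mechanism. To our knowledge, neither its stability under general smooth perturbations nor a lifespan given by a power of $1/\eps$ had been decided. We prove the following.

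\begin{theorem}\label{informal}
Let $4/3<\gamma<2$. Every sufficiently regular perturbation of size $\eps$ of a Lane--Emden star gives a unique classical solution on $[0,c/\eps]$, which stays at distance $O(\eps)$ from the star. This bound does not hold on any longer time scale. Moreover, there are arbitrarily small smooth perturbations which leave a fixed neighborhood of the star.
\end{theorem}

The precise statements are Theorems \ref{main} and \ref{sharp}.

The method comes from the work of M\'esognon-Gireau \cite{MG} on water waves over a large topography, which builds on \cite{BM,MS}; see \cite{FM} for the case without surface tension. Let us describe it on a model equation
$$\partial_t^2\xi+\mathcal A\xi=\text{quadratic terms},$$
where $\mathcal A$ is symmetric, nonnegative and elliptic, with coefficients whose variations are of order one. A space derivative does not commute with $\mathcal A$. The commutator is linear in $\xi$, so a high order energy only satisfies $E'\le CE$, and small solutions are controlled for a logarithmic time. A time derivative does commute with $\mathcal A$, and the energies of time derivatives satisfy $E'\le CE^{3/2}$. One then reads the equation as an elliptic problem to recover the space derivatives, with no integration in time.

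For a star, the profile $b$ plays the role of the topography. There are three further difficulties.

(i) The operator degenerates at the surface and has an infinite dimensional kernel, made of convective motions. During a time $1/\eps$ these move the particles by a distance of order one. We therefore use $D_t$ instead of $\partial_t$, stay in Eulerian coordinates, and estimate the vorticity separately. Material derivatives, degenerate elliptic estimates and the weighted spaces below come from the local theory of the physical vacuum \cite{CS,JM,IT}. The growth rates of the energies in that theory do not vanish at an equilibrium.

(ii) Gravity is of lower order, but it contributes a linear term with a bad sign. This term has to be included exactly in the energy of each material derivative. This is where $\gamma>4/3$ is used.

(iii) The equilibrium is not smooth at the surface. Nonlinear estimates require $N>\alpha+5$ weighted derivatives, while for noninteger $\alpha$ the star itself only has $N<3\alpha+4$ of them. We work with the smallest possible $N$, and prove multilinear estimates for the gravitational field at this regularity.

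The optimality follows from a monotonicity formula for a circulation. It adapts an argument used by Kiselev, Park and Yao \cite{KPY} for incompressible flows in fixed domains.

\subsection{Notations}
\subsubsection{Operators and quantities}
We write $\Omega=\{r>0\}$ and $\ell(x)=\operatorname{dist}(x,\R^3\setminus\Omega)$. Derivatives of $r$ and $v$ are taken in $\Omega$, and repeated indices are summed. The norms of $L^2$ and $L^\infty$ are $|\cdot|_2$ and $|\cdot|_\infty$. We set
$$N=\lfloor\alpha\rfloor+6,\qquad s_n=\frac{n-2-\alpha}2,$$
so that $\alpha+5<N\le\alpha+6$, and $s_n>3/2$ for $n\ge N$. The acoustic operator is
\begin{equation}\label{defL}
(\cL\xi)_i=-\kappa\,\partial_i(r\dv\xi)-\nabla r\cdot\partial_i\xi=-\rho^{-1}\dv\big(p\,(\kappa\dv\xi\;e_i+\partial_i\xi)\big).
\end{equation}

\subsubsection{The gravitational field}
For $0\le\mu\le1$ let $K_\mu(x)=(4\pi)^{-1}(|x|^2+\mu^2)^{-1/2}$. Then $K_\mu\le K_0=K$ and $|\nabla^jK_\mu(x)|\le C_j|x|^{-1-j}$. The \emph{$\mu$-system} is \eqref{EP} with $F=\nabla K_\mu*\rho$. Its potential energy is
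$$\cW_\mu(\rho)=\frac\alpha{\alpha+1}\int\rho^\gamma-\frac12\int\rho\,K_\mu*\rho .$$
Writing $\df f=f(x)-f(y)$, we define, for vector fields $f_1,\dots,f_m$,
$$\cG_m(f_1,\dots,f_m)(x)=\int_\Omega\nabla^{m+1}K_\mu(x-y)\big[\df{f_1},\dots,\df{f_m}\big]\rho(y)\,dy .$$
In particular $\cG_0=F$. Since the measure $\rho\,dy$ is transported by the flow,
\begin{equation}\label{DtG}
D_t\cG_m(f_1,\dots,f_m)=\cG_{m+1}(v,f_1,\dots,f_m)+\sum_i\cG_m(f_1,\dots,D_tf_i,\dots,f_m).
\end{equation}

\subsubsection{Functional spaces}
For an integer $m\ge0$ and a real $s<m+\frac12$, the space $H^{m,s}$ is defined by the norm
$$|f|_{m,s}^2=\sum_{c\le m}\int_\Omega r^{2(m-s)}|\nabla^cf|^2 .$$
The index $m$ measures the regularity in the interior, and $s$ the regularity at the boundary. We use three scales,
$$X^k=H^{k,\frac{k+1-\alpha}2},\qquad Y^k=H^{k,\frac{k-\alpha}2},\qquad Z^k=H^{k,\frac{k-1-\alpha}2},$$
whose weights are $r^{k+\alpha-1}$, $r^{k+\alpha}$ and $r^{k+\alpha+1}$. Thus $Y^0=L^2(\rho\,dx)$, and $\nabla$ maps $X^{k+1}$ to $Y^k$ and $Y^{k+1}$ to $Z^k$.

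\begin{definition}
A continuous function $r\ge0$ on $\R^3$ is \emph{$\Lambda$-nondegenerate} if $\Omega$ is the image of $\Omega_*$ by a $\Lambda$-bi-Lipschitz map and $\Lambda^{-1}\ell\le r\le\Lambda\ell$. It is \emph{$(\Lambda,n)$-admissible} if moreover $|r|_{X^{n-1}}\le\Lambda$. A state or a solution is \emph{smooth} if $r$ is nondegenerate, the boundary is $C^\infty$, and $r,v$ are $C^\infty$ up to the boundary.
\end{definition}

Unless otherwise stated, the constants in $\lesssim$ depend only on $\alpha$, $b$, $\Lambda$ and the indices of the spaces. They do not depend on $\mu$ or $\eps$.

\section{Main result}
We introduce the energies in \S\ref{sec:energy} and study their positivity in \S\ref{sec:stab}. The results are stated in \S\ref{sec:statement}. Existence on large time is proved in \S\ref{sec:proof}, and the optimality of the time scale in \S\ref{sec:sharp}.

\subsection{The energy space}\label{sec:energy}
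The perturbed star and the equilibrium live on different domains, so $r-b$ is not a good unknown in high norms. We use instead the velocity and its material derivatives $v_j=D_t^jv$, which all vanish at equilibrium. Note that $v_1=F-\nabla r$. We set
$$M_n=\sum_{j=0}^n|v_j|_{Y^{n-j}},\qquad M=M_N,\qquad\cN_n=|r|_{X^n}+|v|_{Y^n}.$$
The distance to the star is measured by
$$\dd(r,v)=|r-b_+|_\infty+|v|_{Y^N}+|\nabla r-\nabla K*\rho|_{Y^{N-1}} .$$

\begin{definition}
A \emph{classical solution} on $[0,T]$ is a pair $(r,v)$ such that $r$ is continuous on $[0,T]\times\R^3$, $r(t)$ is nondegenerate and $\cN_N(t)$ is bounded uniformly in $t$, and $(r,v)$ is $C^1$ and satisfies \eqref{EP} in $\{r>0\}$.
\end{definition}

By Lemma \ref{spaces}, $v$ is then uniformly Lipschitz in space. By the first equation of \eqref{EP}, trajectories do not leave $\{r>0\}$ in either direction of time. The flow is therefore bi-Lipschitz from $\Omega_0$ onto $\Omega_t$, and the boundary moves with the gas.

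The linearized force is $-(\cL-\cG_1)$. It is symmetric in $Y^0$, as is classical \cite{Chandra2}. For a smooth state and $\mu>0$, its quadratic form is
\begin{equation}\label{defB}
\begin{aligned}
\cB(\xi)&=\int\rho\,\xi\cdot(\cL\xi-\cG_1\xi)=\cB_0(\xi)-\frac12\iint\nabla^2K_\mu(x-y)[\df\xi,\df\xi]\,\rho(x)\rho(y),\\
\cB_0(\xi)&=\int p\,\big(\kappa(\dv\xi)^2+\partial_i\xi^k\partial_k\xi^i\big).
\end{aligned}
\end{equation}
Since $\partial_i\xi^k\partial_k\xi^i=|\nabla\xi|^2-|\curl\xi|^2$, we have
\begin{equation}\label{garding}
|\xi|_{Y^1}^2\le(\alpha+1)\cB_0(\xi)+|\curl\xi|_{Z^0}^2+C|\xi|_{Y^0}^2 .
\end{equation}
For $a>0$ and a smooth vector field $W$, two integrations by parts give
\begin{equation}\label{null}
\int r^{a+1}\Big(\partial_iW^k\partial_kW^i+\frac{(\dv W)^2}a\Big)=\frac{a+1}a\int r^{a-1}(r\dv W+a\nabla r\cdot W)^2+(a+1)\int r^a\nabla^2r[W,W].
\end{equation}
We take $a=\alpha$ and use $\cG_1\xi=(\nabla F)\xi-\nabla K_\mu*\dv(\rho\xi)$. With $q=\alpha r^{\alpha-1}$ and $h$ defined by $qh=\dv(\rho\xi)$, this yields
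\begin{equation}\label{BQ}
\cB(\xi)=Q_{q,\mu}(h)-\int\rho\,\nabla v_1[\xi,\xi],\qquad Q_{q,\mu}(h)=\int qh^2-\int qh\,K_\mu*(qh).
\end{equation}
Our energies are
$$E_0=|v|_{Y^0}^2+2\cW_\mu(\rho)-2\cW_0(\bar\rho),\qquad E_j=|v_j|_{Y^0}^2+\cB(v_{j-1})\quad(1\le j\le N).$$
The first one is conserved by smooth solutions of the $\mu$-system.

\subsection{The stability condition}\label{sec:stab}
We use the variational characterization of the Lane--Emden star (\cite{AB,Rein}): for $\gamma>4/3$,
\begin{equation}\label{minim}
\cW_0(\rho)\ge\cW_0(\bar\rho)\qquad\text{for all }0\le\rho\in L^1\cap L^\gamma(\R^3)\text{ with }\int\rho=\int\bar\rho .
\end{equation}
As $K_\mu\le K$, it follows that $|v|_{Y^0}^2\le E_0$ for normalized states. The next lemma is a perturbed form of the known linear stability \cite{JangMakino,LinZeng,LWZ}. We set $\bar q=\alpha b_+^{\alpha-1}$.

\begin{lemma}\label{coercive}
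Let $B\supset\Omega_*$ be a ball. There are $c_0,\delta_0>0$ such that, if $q\ge0$ is supported in $B$ and $|q-\bar q|_\infty+\mu\le\delta_0$, then
$$Q_{q,\mu}(h)\ge c_0\int qh^2\qquad\text{whenever}\qquad\int qh=0,\quad\int x\,qh=0 .$$
\end{lemma}

\begin{proof}
In the variable $\sqrt q\,h\in L^2(B)$, the form is that of $1-\sqrt qK_\mu\sqrt q$. The operator $\sqrt qK_\mu\sqrt q$ is Hilbert--Schmidt and depends continuously on $(q,\mu)$, and so do the four independent constraints. It is thus enough to prove that $Q=Q_{\bar q,0}$ is positive on nonzero functions satisfying the constraints.

By \eqref{minim} and density, $Q\ge0$ on the hyperplane $\int\bar qh=0$. If $Q(h)=0$ there, then $h=K*(\bar qh)+\text{const}$ in $\Omega_*$. This formula extends $h$ to a solution of $-\Delta h=\bar qh$ on $\R^3$, which we expand in spherical harmonics.

The radial part is regular at the origin, so it is a multiple of $h_0=\frac2{\alpha-1}b+x\cdot\nabla b$. It vanishes, since $\int\bar qh_0=\frac{3-\alpha}{\alpha-1}\int\bar\rho\ne0$. The part of degree one is a combination of the $\partial_ib$. It vanishes, since $\int x_j\bar q\,\partial_ib=-\delta_{ij}\int\bar\rho$. Finally, let $f(\varrho)$ be a coefficient of degree $l\ge2$. Then $f=O(\varrho^l)$ at zero and $f=O(\varrho^{-l-1})$ at infinity. Since $g=-b'>0$ solves the radial equation of degree one, integration by parts gives
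$$\int_0^\infty\Big(\varrho^2g^2\big((f/g)'\big)^2+\big(l(l+1)-2\big)f^2\Big)d\varrho=0 .$$
Hence $f=0$.
\end{proof}

As a consequence, the acceleration controls the shape of the star. Observe that if $|h|_{W^{1,\infty}(\R^3)}$ is small, the boundary of $\{b+h>0\}$ is a Lipschitz graph over the sphere. The function $(b+h)_+$ is then $\Lambda_0$-nondegenerate, with $\Lambda_0$ depending only on $b$.

\begin{lemma}\label{static}
Let $r$ be $(\Lambda,N)$-admissible and satisfy the first two conditions of \eqref{normal}. Set $a=|\nabla r-\nabla K*\rho|_{L^\infty(\Omega)}$. If $|r-b_+|_\infty+a$ is small enough, depending on $\Lambda$, then $r=(b+h)_+$ with
$$|h|_{W^{1,\infty}(\R^3)}\lesssim a,\qquad\cW_0(\rho)-\cW_0(\bar\rho)\lesssim a^2 .$$
\end{lemma}

\begin{proof}
The domain $\Omega$ contains $0$ and has bounded diameter. Hence $\phi=K*(\rho-\bar\rho)$ is small in $W^{1,\infty}$. In $\Omega$ we write $r-b-\phi=c+\zeta$, with $c$ constant and $\zeta(0)=0$. Then $c$ is small, and $\zeta$ extends to $\R^3$ with $|\zeta|_{W^{1,\infty}}\lesssim a$. So $h=\phi+c+\zeta$ is small in $W^{1,\infty}$. The set $\Omega$ is open and closed in the connected set $\{b+h>0\}$, and therefore $r=(b+h)_+$.

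We have $\rho-\bar\rho=qh$, where $q=\alpha\int_0^1(b+th)_+^{\alpha-1}dt$ is close to $\bar q$. Lemma \ref{coercive} gives
$$c_0\int qh^2\le\int qh(h-\phi)=\int qh\zeta,$$
so $\int qh^2\lesssim a^2$ and $|\phi|_\infty\lesssim a$. The relation $\int qh=0$ gives $|c|\lesssim a$. Thus $|h|_\infty\lesssim a$, and then $|\nabla\phi|_\infty\lesssim|qh|_\infty\lesssim a$. Finally, by convexity of the internal energy and positive definiteness of $K$, we have $\cW_0(\rho)-\cW_0(\bar\rho)\le\int h(\rho-\bar\rho)=\int qh^2$.
\end{proof}

\subsection{Statement of the result}\label{sec:statement}
Differentiating the radial equation for $b$ gives by induction $|\nabla^kb|\lesssim1+\ell^{2+\alpha-k}$ in $\Omega_*$. Since $N<3\alpha+4$, we have $b_+\in X^N$. We set $\Lambda_*=\max(\Lambda_0,1+|b_+|_{X^{N-1}})$.

\begin{theorem}\label{main}
Let $4/3<\gamma<2$ and $\Lambda\ge1$. There are $\eps_0,c,C>0$ with the following property. Let $0<\eps\le\eps_0$, and let $(r^0,v^0)$ be normalized, with $r^0$ $(\Lambda,N)$-admissible and $\dd(r^0,v^0)\le\eps$. Then \eqref{EP} has a unique classical solution on $[0,c/\eps]$ with these data. At each time it is normalized, $r(t)$ is $(\Lambda_*,N)$-admissible, and
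$$\dd(r(t),v(t))\le C\eps,\qquad r(t)=(b+h(t))_+\quad\text{with}\quad|h(t)|_{W^{1,\infty}(\R^3)}\le C\eps .$$
\end{theorem}

In particular, the surface of the star stays within $O(\eps)$ of the sphere $\partial\Omega_*$.

\begin{remark}
The theorem covers all small smooth deformations of the star. Let $\xi\in C^\infty(\overline{\Omega_*})$ satisfy $\int\bar\rho\,\xi=0$, and transport $\bar\rho$ by $x\mapsto x+t\xi(x)$. This motion has a smooth velocity $w$, and its enthalpy is bounded in $X^N$ for small $t$. The quantity $D_t(F-\nabla r)=\cG_1w-\cL w$ is bounded in $Y^{N-1}$ by Proposition \ref{grav}. At $t=\eps$ we obtain an enthalpy $r^0$ with $\dd(r^0,0)=O(\eps)$. Any velocity of size $\eps$ in $Y^N$ with zero momentum can be added.
\end{remark}

For the second result we use cylindrical coordinates $(\varpi,\varphi,z)$. Fix $\chi(\varpi,z)\in C_c^\infty(\Omega_*)$, even in $z$, vanishing near the axis, and equal to $1$ at some point of the plane $z=0$. Consider the normalized data
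\begin{equation}\label{swirl}
r^0=b_+,\qquad v^0=\eps\,\frac{\chi}{\varpi}\,e_\varphi ,
\end{equation}
for which $\dd(r^0,v^0)$ is a constant times $\eps$.

\begin{theorem}\label{sharp}
(1) Let $\eps>0$. If a classical solution with data \eqref{swirl} satisfies $\Omega_t\subset B(0,R)$ and $|\curl v(t)|_\infty\le W$ on $[0,T]$, then
$$T\le\frac{3\pi}8\,\frac{R^6W^2}{\eps^3}.$$
(2) Let $\eps_0$ be given by Theorem \ref{main} for $\Lambda=\Lambda_*$. There is $C>0$ such that, for $0<\eps\le\vartheta\le\eps_0$, the classical solution with data \eqref{swirl} exists up to a time $t\le C\vartheta^2\eps^{-3}$ at which $\dd(r(t),v(t))>\vartheta$.
\end{theorem}

With $\vartheta=L\eps$, we see that a bound $\dd\le L\eps$ fails by the time $CL^2/\eps$, however large $L$ is. So the time scale of Theorem \ref{main} is optimal. With $\vartheta=\eps_0$, we see that the star is nonlinearly unstable for the distance $\dd$. This does not contradict Theorem \ref{rein}, since the energy does not control the vorticity. The upper bound concerns the time of stability; we do not claim that a singularity forms.

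\subsection{Proof of Theorem \ref{main}}\label{sec:proof}
The proof rests on the following a priori estimate.

\begin{proposition}\label{key}
For each $\Lambda$ there are $\delta_1,C>0$ with the following property. Let $0<\mu\le\delta_1$, and let $(r,v)$ be a smooth normalized solution of the $\mu$-system on $[0,T]$. Assume that at each time $r$ is $(\Lambda,N)$-admissible, $|r-b_+|_\infty\le\delta_1$ and $M\le\delta_1$. Then
$$M(t)^2\le C\Big(E_0+M(0)^2+\int_0^tM^3\Big),\qquad0\le t\le T.$$
\end{proposition}

We prove it in three steps.

(i) The material derivatives solve the linearized equation up to quadratic terms (Lemma \ref{quasi}).

(ii) By symmetry, the linear terms cancel in the energy estimates. This controls the material derivatives and the vorticity (Lemma \ref{time}).

(iii) The same equation, read as an elliptic problem, gives the space derivatives (Lemma \ref{recover}).

\medskip
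Let $\cP_j$ be the set of linear combinations, with constant coefficients, of products of entries of $\nabla v_{a_1},\dots,\nabla v_{a_m}$, where $m\ge2$ and $\sum(a_i+1)=j$. Thus $\cP_1=\{0\}$. Since $D_t\partial_if=\partial_iD_tf-\partial_iv\cdot\nabla f$, we have $D_t\cP_j\subset\cP_{j+1}$.

\begin{lemma}\label{quasi}
For a smooth solution of the $\mu$-system and $j\ge1$,
\begin{equation}\label{lin}
v_{j+1}+\cL v_{j-1}-\cG_1v_{j-1}=R_j+S_j,\qquad\curl v_j\in\cP_{j+1}.
\end{equation}
The components of $R_j$ are sums of terms $r\,\partial P$ and $P\,\partial r$ with $P\in\cP_j$. The field $S_j$ is a sum of terms $\cG_m(v_{a_1},\dots,v_{a_m})$ with $m\ge2$ and $\sum(a_i+1)=j$.

If $n\ge N$ and $r$ is $(\Lambda,n)$-admissible, then for $1\le j\le n$,
\begin{equation}\label{rest}
|R_j|_{Y^{n-j}}+|\curl v_j|_{Z^{n-j}}\lesssim M_n^2(1+M_n)^{n}.
\end{equation}
If $n=N$, the same bound holds for $|S_j|_{Y^{N-j}}$. Moreover,
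\begin{equation}\label{initial}
M\lesssim|v|_{Y^N}+|v_1|_{Y^{N-1}}\qquad\text{if the right-hand side is at most }1.
\end{equation}
\end{lemma}

\begin{proof}
We have $D_t\rho=-\rho\dv v$ and $D_tp=-\gamma p\dv v$. Hence, for any vector field $V$,
$$D_t\big(\rho^{-1}\dv(pV)\big)=\rho^{-1}\dv\big(p\,(D_tV-\kappa V\dv v-V\cdot\nabla v)\big).$$
Starting from $-\partial_ir=\rho^{-1}\dv(-pe_i)$, we get by induction
$$-D_t^j\partial_ir=\rho^{-1}\dv\big(p\,(\kappa\dv v_{j-1}\;e_i+\partial_iv_{j-1}+P)\big),$$
where $P$ has components in $\cP_j$. By \eqref{DtG}, $D_t^jF=\cG_1v_{j-1}+S_j$. This proves the equation. The statement on the curl follows by induction from $\curl v_1=0$.

In each product, $\nabla v_{a_i}\in Z^{n-1-a_i}$ and $\sum a_i\le j-2$. So Lemma \ref{products}(1) bounds $P\in\cP_j$ in $Z^{n+1-j}$ for $2\le j\le n+1$, and Lemma \ref{products}(2) gives \eqref{rest}. The bound on $S_j$ is Proposition \ref{grav}. Finally, $R_j$ and $S_j$ only involve $v_0,\dots,v_{j-2}$, and $\cL-\cG_1$ is bounded from $Y^{k+2}$ to $Y^k$ for $k\le N-2$. Hence \eqref{initial} follows from \eqref{lin} by induction on $j$.
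\end{proof}

In the next two lemmas we make the assumptions of Proposition \ref{key}, with $\delta_1$ small, and we set
$$\Theta(t)=E_0+M(0)^2+M(t)^3+\int_0^tM^3 .$$

\begin{lemma}\label{time}
One has $\displaystyle\sum_{j=0}^N|v_j|_{Y^0}^2+|v_{N-1}|_{Y^1}^2+|\curl v|_{Z^{N-1}}^2\lesssim\Theta$.
\end{lemma}

\begin{proof}
\emph{Control of $\frac d{dt}E_j$.} We differentiate \eqref{defB}, using $\frac d{dt}\int\rho f=\int\rho D_tf$. The terms in which $\xi$ is replaced by $D_t\xi$ add up to $2\int\rho\,D_t\xi\cdot(\cL-\cG_1)\xi$. The other terms come from $D_tr$, from $[D_t,\nabla]$, and from the derivative $\nabla^3K_\mu(x-y)[\df v]$ of the kernel. By \eqref{schur}, they are bounded by a constant times
$$|\nabla v|_\infty\Big(\int p|\nabla\xi|^2+\iint\frac{|\df\xi|^2}{|x-y|^3}\rho(x)\rho(y)\Big)\lesssim M|\xi|_{Y^1}^2 .$$
We take $\xi=v_{j-1}$. By \eqref{lin} the linear terms cancel, and Lemma \ref{quasi} gives
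$$\frac d{dt}E_j=2\int\rho\,v_j\cdot(R_j+S_j)+O(M^3)=O(M^3),\qquad1\le j\le N.$$
Since $|E_j|\lesssim M^2$, we obtain $E_j\le C\Theta$.

\emph{Lower bound for $E_j$.} Differentiating $\int\rho v=0$ gives $\int\rho v_{j-1}=0$. Therefore $qh=\dv(\rho v_{j-1})$ satisfies the constraints of Lemma \ref{coercive}, and $Q_{q,\mu}(h)\ge0$ in \eqref{BQ}. Lemma \ref{spaces} gives $|\nabla v_1|\lesssim M\ell^{-1/2}$ and $\int r^{\alpha-1}|\xi|^2\lesssim|\xi|_{Y^1}^2$. Hence $E_j\ge|v_j|_{Y^0}^2-CM^3$. Together with $|v|_{Y^0}^2\le E_0$, this controls all the norms $|v_j|_{Y^0}$.

\emph{Control of $v_{N-1}$ in $Y^1$.} By Proposition \ref{grav},
$$\cB_0(v_{N-1})\le E_N+C|v_{N-1}|_{Y^0}|v_{N-1}|_{Y^1}.$$
We conclude by \eqref{garding}, \eqref{rest} and Young's inequality.

\emph{Control of the vorticity.} The components of $D_t\curl v$ are in $\cP_2$, so they are $O(M^2)$ in $Z^{N-1}$. Lemma \ref{products}(3) gives $\frac d{dt}|\curl v|_{Z^{N-1}}^2\lesssim M^3$.
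\end{proof}

\begin{lemma}\label{recover}
One has $|v_j|_{Y^{N-j}}^2\lesssim\Theta$ for $0\le j\le N$.
\end{lemma}

\begin{proof}
We use a descending induction. The cases $j=N$ and $j=N-1$ are in Lemma \ref{time}. Let $1\le j\le N-1$ and $k=N-1-j$. By \eqref{lin} and Propositions \ref{elliptic} and \ref{grav},
$$|v_{j-1}|_{Y^{k+2}}\lesssim|v_{j+1}|_{Y^k}+|v_{j-1}|_{Y^{k+1}}+|R_j+S_j|_{Y^k}+|\curl v_{j-1}|_{Z^{k+1}} .$$
The first term is controlled by the induction assumption. By Lemma \ref{spaces}(1), the second is at most $\nu|v_{j-1}|_{Y^{k+2}}+C_\nu|v_{j-1}|_{Y^0}$, with $\nu$ as small as we wish. The third is $O(M^2)$. The last is $O(M^2)$ if $j\ge2$, and is controlled by Lemma \ref{time} if $j=1$.
\end{proof}

Lemma \ref{recover} states that $M^2\lesssim\Theta$. For $\delta_1$ small, the term $M(t)^3$ is absorbed in the left-hand side. This proves Proposition \ref{key}.

\begin{proof}[Proof of Theorem \ref{main}]
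\emph{Step 1: smooth data.} Since $Y^{N-1}\subset L^\infty$, Lemma \ref{static} gives $r^0=(b+h)_+$ with $|h|_{W^{1,\infty}}\lesssim\eps$, and $\cW_0(\rho^0)-\cW_0(\bar\rho)\lesssim\eps^2$. Proposition \ref{grav} gives $|r^0|_{X^N}\lesssim1$.

We first replace $r^0$ by $(b+h-\mu)_+$, whose support is compact in $\Omega_0$. We then mollify $b+h$ and $v^0$ at a scale which is small enough, depending on $\mu$. Finally we restore \eqref{normal}: we multiply $r$ by a constant $1+o(1)$, translate by $o(1)$, and subtract a constant $o(1)$ from $v$. The resulting states are smooth. By dominated convergence and the continuity of translations, the functions
$$r^{\frac{N+\alpha-1}2}\nabla^cr,\qquad r^{\frac{N+\alpha}2}\nabla^cv\qquad(c\le N),$$
extended by zero, converge in $L^2(\R^3)$ to those of $(r^0,v^0)$ as $\mu\to0$. For small $\mu$, the new enthalpies are thus $(\Lambda',N)$-admissible, with $\Lambda'$ depending only on $\Lambda$.

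The densities converge uniformly and in $H^{N-1}_{loc}(\Omega_0)$. Hence the fields $\nabla K_\mu*\rho$ converge to $\nabla K*\rho^0$ in $H^{N-1}_{loc}(\Omega_0)$. By \eqref{tight}, a thin boundary layer contributes uniformly little to their $Y^{N-1}$ norms. Using \eqref{initial}, we conclude that $E_0+M(0)^2\lesssim\eps^2$ for all small $\mu$.

\emph{Step 2: a uniform time.} Proposition \ref{smooth} gives a smooth solution of the $\mu$-system with these data. We apply Proposition \ref{key} with the constant $2\Lambda'$. We may take $\delta_1$ less than half the threshold of Lemma \ref{static} for this constant. Choose $C_1$ such that $M(0)\le C_1\eps$ and $C(E_0+M(0)^2)\le C_1^2\eps^2$. Consider the largest subinterval of $[0,c/\eps]$, starting at $0$, on which the solution exists and
$$r\text{ is }(2\Lambda',N)\text{-admissible},\qquad|r-b_+|_\infty\le\delta_1,\qquad M\le2C_1\eps .$$
On this interval, $\int M\,dt\le2C_1c$ and $M^2\le C_1^2\eps^2(1+8CC_1c)$.

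The Lipschitz constant of $v$, and the quantities $|D_t\log r|$ and $|\partial_tr|$, are all $O(M)$. So is $\frac d{dt}|r|_{X^{N-1}}$, by Lemma \ref{products}(2),(3). Thus the admissibility constant and $|r-b_+|_\infty$ increase by $O(c)$. For $c$ and $\eps_0$ small, the three conditions are strictly improved. Moreover $\cN_N$ is bounded, because $\nabla r=F-v_1$. By the continuation statement of Proposition \ref{smooth}, the interval is all of $[0,c/\eps]$.

\emph{Step 3: the limit $\mu\to0$.} The enthalpies are uniformly Lipschitz on $[0,c/\eps]\times\R^3$. The maps $\Omega_*\to\Omega_t$ obtained by composing with the flows are uniformly bi-Lipschitz, and uniformly Lipschitz in $t$. Along a subsequence both converge uniformly, and the limit $r(t)$ is $2\Lambda'$-nondegenerate.

On compact subsets of $\{r>0\}$, the solutions are bounded in $L_t^\infty H^N_x\cap W_t^{1,\infty}H_x^{N-1}$. A further subsequence converges there in $C^1$ to a solution of \eqref{EP}. By lower semicontinuity, it is a normalized classical solution with
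$$|v|_{Y^N}+|\nabla r-F|_{Y^{N-1}}\le2C_1\eps,\qquad|r|_{X^{N-1}}\le2\Lambda',\qquad|r|_{X^N}\lesssim1 .$$
Lemma \ref{static} now gives the bounds on $h$ and $\dd$, and shows that $r(t)$ is $\Lambda_0$-nondegenerate.

By Lemma \ref{spaces}(1), the layer $\{r<\lambda\}$ contributes $O(\lambda)$ to $|r|_{X^{N-1}}^2$. Outside this layer, interpolation shows that $r-b$ tends to zero in $H^{N-1}$ as $\eps\to0$, uniformly in $t$. So $|r|_{X^{N-1}}\le\Lambda_*$ if $\eps_0$ is small.

\emph{Step 4: uniqueness.} We use a relative energy argument, which requires no smallness. Consider two classical solutions with the same data, and let $\eta,\tilde\eta$ be their flows. It is enough to show that they agree for a short time. Set
$$\xi=\tilde\eta-\eta,\qquad A=\nabla\eta,\qquad\tilde A=\nabla\tilde\eta,\qquad B=\tilde A-A,\qquad\Pi(A)=\alpha(\det A)^{-\kappa}.$$
The matrices $A,\tilde A$ are $I+O(t)$ and have bounded time derivatives. In $\Omega_0$, the equation reads
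$$\rho^0\partial_t^2\eta=\dv(p^0\Pi'(A))+\rho^0F\circ\eta .$$
Define
$$H=\int\tfrac12\rho^0|\partial_t\xi|^2+p^0\big(\Pi(\tilde A)-\Pi(A)-\Pi'(A):B\big),\qquad U(t)=\sup_{[0,t]}\int\rho^0|\partial_t\xi|^2+p^0|B|^2 .$$
Then
$$H'=\int p^0\big(\Pi'(\tilde A)-\Pi'(A)-\Pi''(A)B\big):\partial_tA+\int\rho^0\,\partial_t\xi\cdot(\tilde F\circ\tilde\eta-F\circ\eta).$$
For small $t$, the difference of the forces is bounded by $C\int|x-y|^{-3}|\df\xi|\rho^0(y)dy$. By \eqref{schur2}, we get $H'\le CU$, hence $H\le CtU$.

On the other hand,
$$\Pi''(I)[B,B]=\kappa(\tr B)^2+\tr B^2\ge|B|^2-\tfrac12|B-B^T|^2 .$$
Since the acceleration is a gradient, the antisymmetric part of $A^T\partial_tA$ is constant in time. It is therefore the same for both solutions, and $A^T\partial_tB+B^T\partial_t\tilde A$ is symmetric. So the antisymmetric part of $\partial_t(A^TB)$ is $O(|B|)$, which gives
$$|B-B^T|\le Ct|B|+C\int_0^t|B| .$$
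Combining these bounds, $U\le CtU$. Thus $\eta=\tilde\eta$ for small $t$, and the solutions coincide.
\end{proof}

\subsection{Optimality of the time scale}\label{sec:sharp}
\begin{proof}[Proof of Theorem \ref{sharp}]
(1) By the uniqueness just proved, the solution is invariant under rotations about the $z$ axis and under the reflection $z\mapsto-z$. The axis and the equatorial plane are thus preserved by the flow. Let $\Gamma=\varpi v^\varphi$ be the angular momentum and $w=(v^\varpi,v^z)$ the meridional velocity. The second equation of \eqref{EP} becomes
$$D_t\Gamma=0,\qquad D_tw=-\nabla(r-K*\rho)+\frac{\Gamma^2}{\varpi^3}\,e_\varpi .$$

In the $(\varpi,z)$ plane, consider the quarter disc $\Sigma_0=\{\varpi,z\ge0,\ \varpi^2+z^2\le R_1^2\}$. We choose $R_1$ smaller than the radius of the star, and such that $\chi$ vanishes on the circular arc. Let $\Sigma_t$ be the image of $\Sigma_0$ by the flow of $w$, and let $I(t)=\oint_{\partial\Sigma_t}w\cdot dl$, taken counterclockwise. Then $I(0)=0$. Since $\Sigma_t$ lies in a quarter disc of radius $R$, Stokes' formula gives
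$$I(t)\le\frac\pi4R^2W .$$

The function $\Gamma$ vanishes near the axis and on the image of the arc. The remaining part of $\partial\Sigma_t$ is a segment $[0,\varpi_1(t)]$ of the equator. Gradients do not contribute to the derivative of a circulation, so
$$I'(t)=\int_0^{\varpi_1(t)}\frac{\Gamma(t,\varpi,0)^2}{\varpi^3}\,d\varpi .$$
On this segment, $\Gamma$ vanishes at both ends and takes the value $\eps$. Moreover $|\partial_\varpi\Gamma|=\varpi|(\curl v)^z|\le\varpi W$. Therefore
$$I'(t)\ge\frac1{R^4W}\int_0^{\varpi_1(t)}\Gamma^2|\partial_\varpi\Gamma|\,d\varpi\ge\frac{2\eps^3}{3R^4W}.$$
We integrate over $[0,T]$ and compare with the upper bound on $I$.

(2) As long as $\dd\le\vartheta$, Theorem \ref{main} with $\Lambda=\Lambda_*$ extends the solution by a time $c/\eps_0$, and keeps it normalized and $(\Lambda_*,N)$-admissible. On any interval $[0,T]$ where $\dd\le\vartheta$, we can take $R\lesssim1$ and $W\lesssim\vartheta$. By (1), $T\lesssim\vartheta^2\eps^{-3}$. The claim follows.
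\end{proof}

The mechanism is simple. The centrifugal force of the rotating ring is of size $\eps^2$ and is not a gradient. Neither pressure nor gravity can balance it, so it drives a meridional circulation, which reaches the size $\eps$ after a time $1/\eps$. The symmetry keeps the sign of this forcing fixed at all later times. Radial perturbations have no vorticity and do not see this effect.

\appendix
\section{Weighted spaces and the acoustic operator}
The first lemma collects inequalities of Hardy--Sobolev type; see \cite{IT} for related statements. Let $f^\sharp(x)$ be the quadratic mean of $f$ on the ball $B(x,\ell(x)/2)$, and let
$$[f]_m=\sum_{c\le m}\ell^c(\nabla^cf)^\sharp .$$
This is the $H^m$ norm of $f$ on that ball, rescaled to unit size. In the next lemma only, $p$ is a Lebesgue exponent.

\begin{lemma}\label{spaces}
Let $r$ be $\Lambda$-nondegenerate.

(1) If $m'\le m$ and $s'\le s$, then $|f|_{m',s'}\lesssim|f|_{m,s}$. If both inequalities are strict, then $|f|_{m',s'}\le\nu|f|_{m,s}+C_\nu|f|_{Y^0}$ for all $\nu>0$.

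(2) Let $2\le p\le\infty$, $\lambda>2/p$ and $\lambda\ge\frac32-s$; or let $p=\infty$, $\lambda=0$ and $s>\frac32$. Then
$$|\ell^{\lambda-3/p}[f]_m|_{L^p}\lesssim|f|_{m,s}.$$
In particular, when $p=\infty$ and $m\ge2$, one has $|f|\lesssim\ell^{-\lambda}|f|_{m,s}$.

(3) Assume that the product maps $\prod H^{m_i}$ into $L^2$ on a ball. Let $\lambda_i\ge0$ and $\lambda_i\ge\frac32-s_i$, with at least one strict inequality for each $i$. If $t>-\frac12$ and $t+\frac32\ge\sum\lambda_i$, then $|\ell^t\prod g_i|_2\lesssim\prod|g_i|_{m_i,s_i}$.

(4) One has $|fg|_{m,s}\lesssim|f|_{m_1,s_1}|g|_{m_2,s_2}$ if
$$m\le\min(m_1,m_2),\quad m<m_1+m_2-\tfrac32,\quad s\le\min(s_1,s_2),\quad s<s_1+s_2-\tfrac32 .$$
The bound holds separately for each Leibniz term $|r^{m-s}\nabla^{c_1}f\,\nabla^{c_2}g|_2$, $c_1+c_2\le m$.
\end{lemma}

\begin{proof}
On a ball one has the classical Hardy and Hardy--Littlewood inequalities
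\begin{align}
|\ell^\tau g|_{L^p}&\lesssim|\ell^{\tau+1}\nabla g|_{L^p}+|\ell^{\tau+1}g|_{L^p}&&(\tau>-1/p),\label{hardy}\\
|g(x)-g(y)|&\lesssim|x-y|^{1-\lambda}\,|\ell^\lambda\nabla g|_\infty&&(0\le\lambda<1).\label{holder}
\end{align}
They are invariant under bi-Lipschitz maps, so they hold on $\Omega$.

(1) The embedding follows from \eqref{hardy}. If $s'<s$, the layer $\{\ell<\lambda\}$ contributes at most a positive power of $\lambda$ times $|f|_{m,s}$. On its complement we use ordinary interpolation.

(2) For $c\le m$, we have $|\ell^{m-s+3/2-3/p}(\nabla^cf)^\sharp|_{L^p}\lesssim|f|_{m,s}$. This is clear for $p=\infty$, follows from Fubini's theorem for $p=2$, and then holds in between. Since $\ell$ is $1$-Lipschitz, $|\nabla g^\sharp|\le\frac32(\nabla g)^\sharp$. Repeated use of \eqref{hardy} proves the first case. For the second, apply the first case to $f$ and $\nabla f$ with some $\lambda\in(0,1)$, and use \eqref{holder}.

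(3) Increase $\lambda_1$ so that $\lambda=\sum\lambda_i=t+\frac32>1$, and set $1/p_i=\lambda_i/(2\lambda)$. By scaling, $(\prod g_i)^\sharp\lesssim\prod[g_i]_{m_i}$. By Fubini's theorem and H\"older's inequality,
$$\Big|\ell^t\prod g_i\Big|_2\lesssim\prod\big|\ell^{\lambda_i-3/p_i}[g_i]_{m_i}\big|_{L^{p_i}},$$
and (2) applies to each factor.

(4) Let $t=m-s$ and $\lambda_i'=\frac32-s_i+c_i$. Then $t+\frac32\ge\lambda_i'$ and $t+\frac32>\max(0,\lambda_1'+\lambda_2')$. Apply (3) with $\lambda_i=\max(\lambda_i',0)$, slightly increased if $\lambda_i'=0$.
\end{proof}

\begin{lemma}\label{products}
Let $n\ge N$ and let $r$ be $(\Lambda,n)$-admissible.

(1) For $a,a'\ge0$, one has $Z^{n-1-a}\cdot Z^{n-1-a'}\subset Z^{n-1-a-a'}$ and $Y^{n-a}\cdot Y^{n-a'}\subset Y^{n-a-a'}$, whenever the indices are nonnegative.

(2) For $0\le k\le n-2$, one has $|P\nabla r|_{Y^k}+|r\nabla P|_{Y^k}+|rP|_{X^{k+1}}\lesssim|P|_{Z^{k+1}}$.

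(3) Along a smooth solution, for $1\le m\le n-1$ and $s\le s_n+1$,
$$\Big|\frac d{dt}|f|_{m,s}^2\Big|\lesssim|v|_{Y^n}|f|_{m,s}^2+|f|_{m,s}|D_tf|_{m,s}.$$
\end{lemma}

\begin{proof}
Everything follows from Lemma \ref{spaces}(4). For (1) we use $n>\alpha+5$. For (2), $\nabla r\in H^{n-2,s_n}$ gives the bound on $P\nabla r$. In the two other expressions, the Leibniz terms with no derivative on $r$ are bounded directly, and the others are Leibniz terms of $P\nabla r$. For (3), the weight satisfies $|D_tr|\lesssim|\nabla v|_\infty r$. The commutators $[\nabla^c,D_t]f$ consist of Leibniz terms of $\nabla v\,\nabla f$ in $H^{m-1,s-1}$, where $\nabla v\in H^{n-1,s_n}$.
\end{proof}

\begin{proposition}\label{elliptic}
Let $n\ge N$, let $r$ be smooth and $(\Lambda,n)$-admissible, and let $0\le k\le n-2$. For $\xi\in C^\infty(\overline\Omega)$,
$$|\xi|_{Y^{k+2}}\lesssim|\cL\xi|_{Y^k}+|\curl\xi|_{Z^{k+1}}+|\xi|_{Y^0}.$$
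\end{proposition}

\begin{proof}
Let $\|\cdot\|$ be the norm of $L^2(r^{k+\alpha}dx)$ and let $s=(k+2-\alpha)/2$. Fix $\nu$ with $0<2\nu<\min(1,s_n-\frac32)$, and set
$$\cR=|\cL\xi|_{Y^k}+|\curl\xi|_{Z^{k+1}}+|\xi|_{k+1,s-\nu}.$$
By Lemma \ref{spaces}(1), it is enough to prove $\|r\nabla^{k+2}\xi\|\lesssim\cR$.

We write $f\equiv0$ when $\|f\|\lesssim\cR$. This holds for $r\nabla^{k+1}\curl\xi$, $\nabla^k\curl\xi$ and $r^\nu\nabla^{k+1}\xi$. It also holds for $\nabla^cr\,\nabla^{k+2-c}\xi$ when $2\le c\le k+1$. Indeed, these are Leibniz terms in $H^{k-1,s-2}$ of the product of $\nabla^2r\in H^{n-3,s_n-1}$ and $\nabla\xi\in H^{k,s-1-\nu}$.

Lemma \ref{spaces}(2) gives $r|\nabla^2r|\lesssim r^{2\nu}$. So \eqref{null} with $a=k+\alpha+1$ yields
\begin{equation}\label{divcurl}
\|r\nabla W\|\lesssim\|r\dv W+a\nabla r\cdot W\|+\|r\curl W\|+\|r^\nu W\| .
\end{equation}
Set $\xi_l=\Delta^l\xi$ and $\theta_l=\dv\xi_l$, and recall that $\nabla\dv=\Delta+\curl\curl$. Let $2l\le k$, and let $\beta$ be a multi-index of length $k+1-2l$. We choose $i$ with $\beta_i\ge1$ and apply $\partial^{\beta-e_i}\Delta^l$ to $-\alpha(\cL\xi)_i$. This gives
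\begin{equation}\label{star}
r\,\partial^\beta\theta_l+\sum_j\beta_j\,\partial_jr\,\partial^{\beta-e_j}\theta_l+(\alpha+2l)\,\nabla r\cdot\partial^\beta\xi_l\equiv0 .
\end{equation}
We prove, by descending induction from $l=\lfloor k/2\rfloor$, that
\begin{equation}\label{claim}
r\nabla^{k+1-2l}\theta_l\equiv0 .
\end{equation}

\emph{The case $k=2l+1$.} Summing \eqref{star} over $\beta=2e_i$ gives $r\Delta\theta_l+a\nabla r\cdot\nabla\theta_l\equiv0$. We apply \eqref{divcurl} to $W=\nabla\theta_l$.

\emph{The case $k=2l$.} Let $V_i\equiv0$ be the left-hand side of \eqref{star} for $\beta=e_i$. Then
$$\dv V=r^{-a}\dv(r^{a+1}\nabla\theta_l)+E,\qquad|E|\lesssim|\nabla^2r||\nabla^{k+1}\xi|+|\nabla^{k+1}\curl\xi|,$$
so $rE\equiv0$. Multiplying by $r^a\theta_l$ and integrating by parts, we get
$$\|r\nabla\theta_l\|^2\lesssim\cR\,(\|r\nabla\theta_l\|+\|\theta_l\|).$$
By \eqref{hardy}, $\|\theta_l\|\lesssim\|r\nabla\theta_l\|+\cR$, and \eqref{claim} follows.

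\emph{The induction step.} Assume \eqref{claim} for some $l$. By \eqref{hardy}, $\nabla^{k-2l}\theta_l\equiv0$. For $W=\partial^\beta\xi_l$, we then have $r\dv W\equiv0$, and $\nabla r\cdot W\equiv0$ by \eqref{star}. So \eqref{divcurl} gives $r\nabla^{k+2-2l}\xi_l\equiv0$. If $l\ge1$, this implies \eqref{claim} for $l-1$, because $\nabla\theta_{l-1}=\xi_l+\curl\curl\xi_{l-1}$. If $l=0$, it is the desired estimate.
\end{proof}

\section{The gravitational field}
For a nondegenerate $r$, we have
\begin{equation}\label{schur}
\iint\frac{|\df\xi|^2}{|x-y|^4}\,\rho(x)\rho(y)\,dx\,dy\lesssim|\xi|_{Y^1}^2 .
\end{equation}
Indeed, in the region $|x-y|\le\ell(x)/2$ we write $\df\xi$ as an integral of $\nabla\xi$ over a segment, and obtain the bound $\int\ell^{2\alpha}|\nabla\xi|^2$. In the other region $\ell(x)+\ell(y)\lesssim|x-y|$. Since $|x-y|^{\alpha-4}$ is locally integrable for $\alpha>1$, we obtain the bound $\int\rho|\xi|^2$. By the Cauchy--Schwarz inequality, \eqref{schur} implies
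\begin{equation}\label{schur2}
\Big|\int\frac{|\df\xi|}{|x-y|^3}\,\rho(y)\,dy\Big|_{Y^0}\lesssim|\xi|_{Y^1}.
\end{equation}

\begin{proposition}\label{grav}
Let $r$ be $(\Lambda,N)$-admissible, $0\le\mu\le1$ and $0\le m\le N$. Let $k,a_1,\dots,a_m$ be nonnegative integers with $k+\sum a_i\le N-1$. Then
$$|\cG_m(f_1,\dots,f_m)|_{Y^k}\lesssim\prod_i|f_i|_{Y^{N-a_i}}.$$
In particular $|\cG_1\xi|_{Y^k}\lesssim|\xi|_{Y^{k+1}}$ for $k\le N-1$, and $|F|_{Y^{N-1}}\lesssim1$. Moreover, for some $\nu>0$,
\begin{equation}\label{tight}
\sum_{c\le N-1}\int r^{N-1+\alpha-\nu}|\nabla^cF|^2\lesssim1 .
\end{equation}
\end{proposition}

\begin{proof}
Assume $|f_i|_{Y^{N-a_i}}=1$, and set $A=\sum a_i$. If some $a_i$ equals $N-1$, then $k=0$, the other fields are Lipschitz, and \eqref{schur2} applies. So let all $a_i\le N-2$.

We have $f_i\in H^{N-a_i,\,s_N+1-a_i/2}$. Lemma \ref{spaces}(2) and \eqref{holder} give
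\begin{equation}\label{sizes}
[\nabla f_i]_{N-1-a_i}\lesssim\ell^{-a_i/2},\qquad|\df{f_i}|\lesssim|x-y|^{1-a_i/2}\ \text{ if }a_i\le1,\qquad|f_i|\lesssim\ell^{1-a_i/2}\ \text{ if }a_i\ge2 .
\end{equation}
Likewise $[r]_{N-1}\lesssim\ell$, and by composition $[\rho]_{N-1}\lesssim\ell^\alpha$. Fix $1<\alpha'<\alpha$ and set
$$\tau=\frac{k+\alpha}2,\qquad\sigma=1+\alpha'-k-\frac A2 .$$
Since $k+A\le\alpha+5$, we have
\begin{equation}\label{room}
\tau+\sigma\ge\alpha'-\tfrac32>-\tfrac12 .
\end{equation}

We must bound $\ell^\tau\nabla^c\cG_m$ in $L^2$ for $c\le k$. Cover $\Omega$, with bounded overlap, by balls $B_0=B(x_0,\ell_0/4)$, where $\ell_0=\ell(x_0)$. For $x\in B_0$, we split the integral with a smooth cutoff function of $(x-y)/\ell_0$. The near part is supported in $|x-y|\le\ell_0/4$, and the far part in $|x-y|\ge\ell_0/8$.

\emph{Near part.} Put $y=x-z$ and $\df{f_i}=\int_0^1z\cdot\nabla f_i(x-tz)dt$. The near part is a superposition of products of translates of the $\nabla f_i$ and of $\rho$. Its kernel does not depend on $x$, is $O(|z|^{-2})$, and so has mass $O(\ell_0)$. By \eqref{sizes} and the usual product law, each product has size $\ell_0^{\alpha-A/2}$ in the rescaled space $H^{N-1-A}(B_0)\subset H^k(B_0)$. The derivatives of order $c\le k$ of the near part therefore have quadratic mean $O(\ell_0^\sigma)$ on $B_0$. This is enough, since $\ell^{\tau+\sigma}\in L^2$ by \eqref{room}.

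\emph{Far part.} We differentiate under the integral. An undifferentiated factor $\df{f_i}$ is bounded by \eqref{sizes} if $a_i\le1$, and by $|f_i(x)|+C\ell(y)^{1-a_i/2}$ if $a_i\ge2$. We obtain a sum of terms
$$\prod_{i\in I}|\nabla^{c_i}f_i(x)|\int_{|x-y|\ge\ell_0/8}|x-y|^{-u}\,\ell(y)^{\alpha-u'}dy .$$
Here $\sum c_i\le c$, and $d_i=c_i+a_i/2-1\ge0$ for $i\in I$. With $d=\sum_Id_i$, a count of the powers gives
$$3-u+\alpha-u'=1+\alpha-c-\frac A2+d,\qquad0\le u'\le\frac{N-3}2<\alpha+1 .$$
For $t>-1$ and $R\gtrsim\ell(x)$, one has $\int_{B(x,R)\cap\Omega}\ell^t\lesssim R^{3+t}$. Summing over dyadic values of $R$, we see that the integral is $O(1+\ell(x)^{\sigma+d})$.

It remains to bound $\ell^t\prod_I|\nabla^{c_i}f_i|$ in $L^2$, for $t=\tau$ and $t=\tau+\sigma+d$. If $I$ is empty, this follows from \eqref{room}. Otherwise we apply Lemma \ref{spaces}(3) to $\nabla^{c_i}f_i\in H^{N-a_i-c_i,\,s_N-d_i}$, with $\lambda_i=d_i$. The interior condition holds because $\sum(a_i+c_i)\le N-1$. For the second value of $t$, \eqref{room} gives $t>d-\frac12$. For the first,
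$$d\le k+\frac A2-1\le\tau+\frac32,$$
again because $k+A\le\alpha+5$.

When $m=0$ the set $I$ is empty, and the strict inequality in \eqref{room} gives \eqref{tight}.
\end{proof}

\section{Smooth solutions of the regularized system}
We call \emph{free system} the system \eqref{EP} with $F=0$. We use the following consequence of the uniqueness, well-posedness and continuation theorems of Ifrim and Tataru \cite[Theorems 1, 2 and 4]{IT}: \emph{for every $\kappa>0$, each smooth state generates a smooth solution of the free system on some interval $[0,T]$, $T>0$.}

\begin{proposition}\label{smooth}
Let $\mu>0$. Each smooth state generates a smooth solution of the $\mu$-system. This solution extends beyond any finite time up to which $\cN_N$ and the nondegeneracy constant remain bounded.
\end{proposition}

\begin{proof}
\emph{Step 1: higher order estimates.} This step applies both to the free system and to the $\mu$-system. Let $n\ge N+1$. Here $C$ depends on $\mu$, $n$, the nondegeneracy constant and $\cN_{n-1}$. In particular $r$ is $(C,n)$-admissible. We claim that
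$$\mathcal E_n=|v_n|_{Y^0}^2+\cB_0(v_{n-1})+|\curl v|_{Z^{n-1}}^2$$
satisfies
\begin{equation}\label{tame}
C^{-1}(1+\cN_n)^2\le1+|\mathcal E_n|\le C(1+\cN_n)^2,\qquad\Big|\frac d{dt}\mathcal E_n\Big|\le C(1+\cN_n)^2 .
\end{equation}

Since $K_\mu$ is smooth, we can expand the differences in $\cG_m$ and use Lemma \ref{products}(1). This gives $|F|_{Y^n}\le C$, and
$$|\cG_m(f_1,\dots,f_m)|_{Y^k}\le C\prod|f_i|_{Y^{n-1-a_i}}\qquad\text{for }k+\sum a_i\le n-1 .$$
The induction used for \eqref{initial} then gives $M_{n-1}\le C$. Using \eqref{rest} at the level $n-1$, we obtain
$$|D_t^jF|_{Y^{n-j}}\le C\quad(j\le n),\qquad|R_j|_{Y^{n-1-j}}+|\curl v_j|_{Z^{n-1-j}}\le C\quad(1\le j\le n-1).$$
An ascending induction on \eqref{lin} now gives $M_n\le C(1+\cN_n)$, and hence the upper bound on $\mathcal E_n$. The lower bound follows from \eqref{garding}, from the descending induction of Lemma \ref{recover}, and from $\nabla r=F-v_1$.

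For the time derivative we argue as in Lemma \ref{time}, with $D_t^nF$ as a source term. Two estimates must be linear in the highest norm. The first is $|P|_{Z^1}\le CM_n$ for $P\in\cP_n$. To prove it, put a factor with the largest $a_i$ in $Z^{n-1-a_i}$ and the other factors in $Z^{n-2-a_i}$, and use Lemma \ref{spaces}(4) with $n-2>\alpha+4$. The second concerns the vorticity, where we meet Leibniz terms of $\nabla v\,\nabla v$ in $Z^{n-1}$. Apart from the undifferentiated term, which is bounded, these are Leibniz terms of $\nabla^2v\,\nabla v$ in $H^{n-2,s_n-1}$. They are $O(|v|_{Y^n}|v|_{Y^{n-1}})$, since $s_{n-1}>3/2$. This proves \eqref{tame}.

\emph{Step 2: continuation.} Suppose that $\cN_N$ and the nondegeneracy constant are bounded on $[0,T^*)$. By \eqref{tame}, Gronwall's lemma and induction on $n$, every $\cN_n$ is bounded. By Lemma \ref{spaces}(2), so are all derivatives of $r$ and $v$. The flow therefore converges in $C^\infty(\overline{\Omega_0})$ to a bi-Lipschitz embedding as $t\to T^*$, and the solution converges to a smooth state. The continuation statement thus follows from local existence. In particular, it holds for the free system.

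\emph{Step 3: local existence by splitting.} Fix a time step $\tau\le1$. We alternately solve the free system during a time $\tau$, and replace $(r,v)$ by $(r,v+\tau F)$, where $F=\nabla K_\mu*\rho$. We compute $\mathcal E_n$ with the free system, so that each $v_j$ is a differential polynomial in $(r,v)$.

The function $\tau\mapsto\mathcal E_n(r,v+\tau F)$ is a polynomial whose degree is bounded in terms of $n$. By \eqref{tame}, it is bounded on $[0,1]$ by $C(1+|\mathcal E_n(r,v)|)$. The same is then true of its derivative. So both operations multiply $1+|\mathcal E_n|$ by at most $e^{C\tau}$.

As long as $t\le1$, and $\cN_N$ and the nondegeneracy constant are at most twice their initial values, this bounds $\cN_{N+1}$. By Lemma \ref{products}(2),(3) with $n=N+1$, and the Lipschitz bound on $v$, these two quantities then vary by $O(t+\tau)$. In view of Step 2, the scheme is defined for small $\tau$ on an interval $[0,T]$ independent of $\tau$. By induction on $n$, every $\cN_n$ is bounded there, uniformly in $\tau$.

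The flows $\eta$ and the velocities $V=v\circ\eta$ are bounded in $C^\infty(\overline{\Omega_0})$, and
$$\partial_t\eta=V,\qquad r\circ\eta=r^0(\det\nabla\eta)^{-\kappa},\qquad V(t)=v^0+\int_0^t(F-\nabla r)\circ\eta+O(\tau).$$
By Ascoli's theorem, a subsequence converges as $\tau\to0$ to a smooth solution of the $\mu$-system.
\end{proof}

\end{document}
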